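\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\bA}{\mathbb A}
\newcommand{\bB}{\mathbb B}
\newcommand{\bM}{\mathbb M}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\be}{\mathbf e}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\epsilon}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\convdist}{\stackrel{\mathrm d}{\longrightarrow}}
\newcommand{\eqdist}{\stackrel{\mathrm d}{=}}

\begin{document}

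\title[The scaling limit of maps with girth constraints]{The scaling limit of random planar maps with arbitrary girth and face degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix an integer $d\ge3$ and any nonempty set $\cD$ of integers that are at least $d$. Let $M_n$ be uniform among the rooted planar maps with $n$ edges, girth at least $d$, and all face degrees in $\cD$. We prove that, once distances are multiplied by $cn^{-1/4}$, the map $M_n$ converges in distribution to the Brownian map in the Gromov--Hausdorff--Prokhorov sense. The same holds if every cycle of length $d$ is also required to bound a face, and for Boltzmann versions of both models. The constant $c$ is read off from a single generating function. The proof encodes maps with two marked vertices by labelled trees. The encoding misses some constraints near the two marks, and we deal with these by exchanging the roles of the marks.
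\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

The main result needs little preparation. The \emph{girth} of a map is the length of its shortest cycle. Fix $d\ge 3$ and a nonempty set $\cD\subset\{d,d+1,\ldots\}$, finite or infinite. Let $\mathcal G_n$ be the set of rooted planar maps with $n$ edges, girth at least $d$, and all face degrees in $\cD$. Let $\mathcal I_n\subset\mathcal G_n$ consist of the maps in which every cycle of length $d$ bounds a face, and let $(\cM_n)$ be either of the sequences $(\mathcal G_n)$ and $(\mathcal I_n)$. Face degrees sum to $2n$, so we only consider values of $n$ for which $\gcd\cD$ divides $2n$.

\begin{thm}\label{thm:main}
The set $\cM_n$ is nonempty for all large such $n$. Let $M_n$ be a uniformly random element of $\cM_n$, let $\dist$ be its graph distance, and let $\mu_n$ be the uniform probability measure on its vertex set $V(M_n)$. There is a constant $c\in(0,\infty)$ such that
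\begin{equation}\label{eq:main}
\big(V(M_n),\,cn^{-1/4}\dist,\,\mu_n\big)\convdist(\mathbf S,D^*,\mu)
\end{equation}
for the Gromov--Hausdorff--Prokhorov distance, where $(\mathbf S,D^*,\mu)$ is the Brownian map.
\end{thm}

The theorem covers simple $p$-angulations and $p$-angulations of girth $p$ for every $p\ge3$, as well as $4$-connected triangulations, uniform simple maps and uniform simple bipartite maps.

We deduce it from a weighted statement. For $d\ge2$, call a map \emph{$d$-irreducible} if each of its cycles of length at most $d$ bounds a face. Let $(q_k)$ be nonnegative weights whose support $\cD$ is a nonempty subset of $\{k:k\ge\max(d,3)\}$. Write $z_q$ for the radius of convergence of $\sum_kq_kz^k$, and assume that
\begin{equation}\label{eq:hyp}
z_q=\infty,\qquad\text{or}\qquad 0<z_q<\infty\ \text{ and }\ \sum_k\sqrt k\,q_kz_q^k=\infty .
\end{equation}
The \emph{weight} of a map $M$ is $q(M)=\prod_fq_{\deg f}$, the product being over its faces.

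\begin{thm}\label{thm:weighted}
Let $M_n$ be a rooted $d$-irreducible map with $n$ edges, chosen with probability proportional to its weight. Then $M_n$ is well defined for all large $n$ such that $\gcd\cD$ divides $2n$, and \eqref{eq:main} holds with
\[
c=\Big(\frac{3\gamma}{2\eps}\Big)^{1/2}.
\]
Here $\eps=2$ if all elements of $\cD$ are even, $\eps=1$ otherwise, and $\gamma$ is defined by \eqref{eq:gamma} below.
\end{thm}

The indicator function of any set $\cD$ satisfies \eqref{eq:hyp}. When all faces have degree at least $d$, having girth at least $d$ is the same as being $(d-1)$-irreducible. So Theorem~\ref{thm:weighted} implies Theorem~\ref{thm:main}. Appendix~\ref{sec:constants} evaluates $c$ in five examples.

Convergence to the Brownian map was first proved by Le Gall \cite{LG13} and Miermont \cite{Mi13}. Without constraints on cycles it is now known in great generality; see for instance \cite{Ab,AA21,BJM,Ma}. To our knowledge, three cases of Theorem~\ref{thm:main} had been established before. Simple triangulations and simple quadrangulations are due to Addario-Berry and Albenque \cite{AA17}, and irreducible quadrangulations to Fleurat \cite{Fl}. For uniform simple maps, the distance profile was found by Bernardi, Collet and Fusy \cite{BCF}, and work in preparation on the full limit is mentioned in \cite{AA17}. Stufler \cite{St} recently proved convergence for non-separable maps. He lists simple maps, simple bipartite maps and simple $p$-angulations among the potential applications of his method.

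The proofs in \cite{Fl,St} pass through a core of a model whose limit is already known. It is not clear what that model should be for larger girths, since emptying the short cycles of a $p$-angulation creates faces of other degrees. We therefore work directly with the constrained maps. These have been enumerated bijectively by Bernardi and Fusy \cite{BF} and by Bouttier and Guitter \cite{BG14}, and we use the slice decomposition of the latter authors. As in \cite{AA17}, the limit is identified by Le Gall's rerooting argument \cite[Section 8]{LG13}, so we give no new proof of the uniqueness of the Brownian map.

\subsection{The Brownian map}
Let $\be$ be a standard Brownian excursion on $[0,1]$. Given $\be$, let $Z$ be a continuous centred Gaussian process with $\mathrm{Cov}(Z_s,Z_t)=\min_{[s,t]}\be$ for $s\le t$. For $s\le t$ put
\[
D^\circ(s,t)=D^\circ(t,s)=Z_s+Z_t-2\max\Big(\min_{[s,t]}Z,\ \min_{[0,s]\cup[t,1]}Z\Big),
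\]
and write $s\sim_\be t$ if $\be_s=\be_t=\min_{[s,t]}\be$. Let $D^*$ be the largest pseudo-metric that is bounded by $D^\circ$ and vanishes on all pairs $s\sim_\be t$. The Brownian map is the quotient $\mathbf S=[0,1]/\{D^*=0\}$, with the distance $D^*$ and the image $\mu$ of Lebesgue measure. If $\mathsf u,\mathsf v$ are independent and uniform on $[0,1]$, and independent of $(\be,Z)$, then by \cite[Corollary 7.3]{LG13},
\begin{equation}\label{eq:reroot}
D^*(\mathsf u,\mathsf v)\eqdist-\min Z .
\end{equation}

\subsection{An overview of the proof}
Cutting a map along a geodesic between two vertices $y$ and $o$ produces a \emph{slice}. Irreducible slices are encoded by labelled trees with finitely many types. The labels are not distances. They do, however, give the usual upper bound on all distances, and they give the single distance $\dist(y,o)$ exactly. This is all that the rerooting argument needs, so no analogue of the winding estimates of \cite{AA17} is required.

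Two difficulties remain. The first is that the label increments are not centred at each node. We show that they are centred on average, and compute their variance, by solving the linearized recursion for slices.

The second is that closing up an irreducible slice can create short cycles separating $y$ from $o$. Forbidding these is a conditioning whose probability does not tend to one. Such cycles lie close to $y$ or close to $o$. Near $y$ they depend only on the top of the tree, which is asymptotically independent of everything else. Near $o$, where the labels are minimal, the tree gives no convenient description. We therefore introduce an intermediate class of maps that is symmetric in $y$ and $o$, and apply the argument at $y$ twice.

\subsection{Outline}
Section~\ref{sec:slices} introduces slices, and Section~\ref{sec:bij} encodes them by trees. Section~\ref{sec:snake} proves convergence of these trees to the Brownian snake. Section~\ref{sec:cycles} deals with short separating cycles, and Section~\ref{sec:proof} completes the proof of Theorem~\ref{thm:weighted}.

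\subsection{Notation}
From now on $d\ge2$ and $(q_k)$ are as in Theorem~\ref{thm:weighted}, and ``irreducible'' means $d$-irreducible. Cycles have no repeated vertices. A cycle is \emph{short} if its length is at most $d$, and $|L|$ is the number of edges of a path $L$.

Faces have their degrees in $\cD$, with the possible exception of a distinguished outer face. The \emph{size} of a map is the sum of its face degrees. An outer face is not counted in the size or in the weight. A map with an outer face is irreducible if every short cycle bounds an inner face.

Put $g=\mathrm{lcm}(2,\gcd\cD)$. A map of the sphere with $n$ edges has size $N=2n\in g\Z$, and all limits in $N$ are taken along $g\Z$. By Euler's formula such a map has between $n/3+2$ and $n+1$ vertices. We refer to \cite[Section 6]{Mi09} for the Gromov--Hausdorff--Prokhorov (GHP) distance and its version with marked points.

\section{Slices and strips}\label{sec:slices}

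The following observation is used whenever maps are glued together.

\begin{lem}\label{lem:glue}
Let a graph be the union of two subgraphs $X$ and $Y$, with intersection $I$. Suppose that $Y$ has girth at least $d$. Suppose also that any path in $X$ that joins two distinct vertices of $I$ and uses no edge of $I$ is strictly longer than their distance in $I$. Then every short cycle lies in $X$ or in $Y$.
\end{lem}
\begin{proof}
Otherwise some short cycle has an edge in $X\setminus I$ and an edge $e$ in $Y\setminus I$. Replace each of its maximal subpaths made of edges of $X\setminus I$ by a shortest path in $I$. The result is a closed walk in $Y$ of length less than $d$. It uses $e$ exactly once, so it contains a cycle, a contradiction.
\end{proof}

\begin{dfn}
A \emph{nontrivial slice} is a map $S$ whose outer face is bounded by a cycle made of an edge $ab$ (the \emph{base}), a path $L$ from $a$ to a vertex $o$ (the \emph{apex}), and a path $R$ from $b$ to $o$. Writing $S^\circ$ for $S$ without its base, we require that $L$ is a geodesic in $S^\circ$, that $R$ is the only geodesic from $b$ to $o$ in $S^\circ$, and that $|L|\ge|R|$. The \emph{tilt} of $S$ is $|L|-|R|$.

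There are also two \emph{trivial slices}, each a single edge $ab$. One has $o=b$ and tilt $1$. The other has $o=a$ and tilt $-1$.
\end{dfn}

We draw the base at the top with $a$ on the left, and call $L$ and $R$ the left and right \emph{sides}. Since $|L|\ge|R|$ in a nontrivial slice, $R$ is also the only geodesic from $b$ to $o$ in $S$ itself. The \emph{height} $h$ is the distance to $o$ in $S^\circ$ (in $S$, if $S$ is trivial), up to an additive constant. An edge is \emph{descending} if $h$ decreases by one along it.

Let $S_1,\ldots,S_k$ be slices, and prolong both sides of each by an infinite descending path attached at its apex. Glue the right side of $S_i$ to the left side of $S_{i+1}$ for each $i<k$, starting from the top. The heights can be chosen to agree along the gluings. The left side of $S_1$ and the right side of $S_k$ merge at the lowest of the $k$ apexes, and we erase the infinite path below this vertex. The resulting map is the \emph{strip} of $S_1,\ldots,S_k$. The bases form a path along its top.

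\begin{lem}\label{lem:strip}
A strip of irreducible slices is irreducible if all the tilts lie in $\{-1,0,1\}$, or if there are only two slices.
\end{lem}
\begin{proof}
Add the slices one at a time. Apply Lemma~\ref{lem:glue} with $X$ the strip built so far, $I$ its right side, and $Y$ the next slice. It suffices that $I$ be the only geodesic in $X$ between any two of its vertices. If $X$ is a single slice, this was noted above. If the tilts lie in $\{-1,0,1\}$, then $h$ is $1$-Lipschitz on $X$, and by induction each vertex of $I$ has only one descending edge in $X$. The property follows.
\end{proof}

The \emph{leftmost geodesic} from a corner to a vertex $o$ always takes the first edge leading closer to $o$, counterclockwise from that corner or from the edge by which it arrived. Leftmost geodesics from the corners of the outer face do not cross. The region between two consecutive ones is a slice with tilt in $\{-1,0,1\}$, whose right side is the only geodesic in it because it is leftmost. This gives the standard slice decomposition, which involves no constraint on cycles.

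\begin{fact}[\cite{BG12,BG14}]\label{fact:std}
Cutting along leftmost geodesics gives the following two bijections.
\begin{enumerate}
\item[(i)] For $j\ge2$, slices $S$ of tilt $j$ whose base is incident to an inner face of degree $k$ correspond to sequences of $k-1$ slices with tilts in $\{-1,0,1\}$ summing to $j$. Here one cuts $S^\circ$. The inverse forms the strip and adds a base over its top.
\item[(ii)] Maps with a marked vertex $o$ and a root corner, in a face of degree $k$, correspond to sequences of $k$ slices with tilts in $\{-1,0,1\}$ summing to $0$. The inverse forms the strip and glues its two sides together. Heights become distances to $o$.
\end{enumerate}
\end{fact}

If $S$ is a nontrivial slice of tilt $1$, we write $W(S)$ for the map of the sphere obtained by gluing $L$ to the path formed by the base and $R$. It has two marked vertices, $y=a$ and $o$, at distance $|L|$ from each other. We call the image of $L$ the \emph{seam}.

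\section{Bijections for irreducible maps}\label{sec:bij}

\subsection{A bijection between slices and trees}
Consider three ways of building a slice of tilt $j\in\{0,\ldots,d+1\}$ from irreducible slices.
\begin{itemize}
\item[(F)] If $j\ge d$, take $k\in\cD$ and $k-1$ slices with tilts in $\{-1,0,1\}$ summing to $j$. Form their strip and add a base.
\item[(B)] If $j\le d-1$, take $1\le m\le j+1$, a slice $S'$ of tilt $j-m$, and a slice $S''$ of tilt $m+1$. Here $S'$ must be nontrivial unless its tilt is $-1$. Form their strip, keep the base of $S'$ as the base, and make the base of $S''$ the first edge of the right side.
\item[(L)] If $j=d-1$ and $d\in\cD$, take a single face of degree $d$, with $o=b$.
\end{itemize}
The next proposition is the recursion of Bouttier and Guitter \cite{BG14}. We include a proof because we need its geometric form.

\begin{prop}\label{prop:rules}
These rules produce irreducible slices, and each nontrivial irreducible slice of tilt $j\in\{0,\ldots,d+1\}$ is produced exactly once.
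\end{prop}
\begin{proof}
For $j\ge d$ we use Fact~\ref{fact:std}(i). Each nontrivial piece of an irreducible slice lies inside one of its cycles, so is irreducible. Conversely, the strip is irreducible by Lemma~\ref{lem:strip}, and any cycle through the new base has length at least $j+1>d$.

Now let $S$ be irreducible with tilt $j\le d-1$. If $o=b$, the outer cycle has length $j+1\le d$, and we are in case (L). Otherwise let $bb'$ be the first edge of $R$, let $p=|R|$, and let $p+m$ be the distance from $b$ to $o$ once $bb'$ is deleted. Uniqueness of $R$ gives $m\ge1$. The path formed by the base and $L$ gives $m\le j+1$.

If $m=j+1$, then $S$ with base $bb'$ is a slice $S''$ of tilt $j+2$, and we take $S'$ trivial. If $m\le j$, delete $ab$ and $bb'$ and cut along the leftmost geodesic from $b$ to $o$, which has length $p+m$. This geodesic follows $L$ once it meets $L$, and follows $R$ once it returns to $R$. To its left is a slice $S'$ with base $ab$ and tilt $j-m$. To its right is a slice $S''$ with base $bb'$ and tilt $m+1$. Both lie inside cycles of $S$, so are irreducible.

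Conversely, let $S$ be built by (B). It is irreducible by Lemma~\ref{lem:strip}. The vertex $b$ is not on the left side, since otherwise $S'$ would be bounded by a cycle of length $j-m+1<d$. So the outer boundary of $S$ is a cycle. Normalize the heights in the strip so that $h(o)=0$, and put $p=h(b')+1$. Then $h(b)=p+m$ and $h(a)=p+j$, and $h$ is $1$-Lipschitz along all edges other than $ab$ and $bb'$.

A path from $b$ to $o$ in $S^\circ$ that avoids $bb'$ has length at least $p+m>p$. Hence the new right side is the only geodesic from $b$. A path from $a$ to $o$ in $S^\circ$ has length at least $p+j$ unless it steps from $b$ to $b'$. If it does, its part from $a$ to $b$ forms a cycle with the base, so has length at least $d-1\ge j$. The total length is again at least $p+j$. Thus $S$ is a slice of tilt $j$. Finally, the right side of $S'$ is the leftmost geodesic from $b$ in $S$ without $bb'$, so the two constructions are inverse to each other.
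\end{proof}

Each piece either has fewer faces than the original slice, or has the same faces and a larger tilt. So the decomposition terminates, and encodes a slice by a finite plane tree whose nodes are slices. The leaves are trivial slices or are of kind (L). The \emph{type} of a nontrivial node is its tilt; trivial leaves have no type.

Let $U_j(x)$ be the generating function of nontrivial irreducible slices of tilt $j$, counted with their weights, where $x$ marks the size. Put
\[
U_{-1}=1,\qquad r=\sqrt{1+U_1},\qquad P(t)=t^{-1}+U_0+r^2t .
\]
Then
\begin{align}
U_j&=q_dx^d\mathbf 1_{j=d-1}+\sum_{m=1}^{j+1}U_{j-m}U_{m+1} &&(0\le j\le d-1),\label{eq:sysB}\\
U_j&=[t^j]\sum_kq_kx^kP(t)^{k-1} &&(j\ge d).\label{eq:sysF}
\end{align}
The equations with $j\le d+1$ form a closed system.

\subsection{Pointed maps}
A \emph{pocket} of a map $M$ is a face of a connected submap that has degree at most $d$ and is not a face of $M$. It is an open disc containing at least one edge of $M$.

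\begin{lem}\label{lem:pocket}
In Fact~\ref{fact:std}(ii), all the slices are irreducible if and only if every pocket contains the root face or the vertex $o$.
\end{lem}
\begin{proof}
The interior of each slice is embedded in $M$. So if a short cycle of a slice has an edge inside it, its inside is a pocket containing neither the root face nor $o$.

Conversely, suppose that a pocket contains neither. Take the universal cover of the sphere punctured at $o$ and at a point of the root face, and add a single point above $o$. The lift of $M$ is the strip obtained by repeating the sequence of slices periodically. The pocket is simply connected, so it lifts to a disc that meets finitely many slices and is bounded by a closed walk of length at most $d$. This walk contains a short cycle enclosing the disc, and hence enclosing an edge. By Lemma~\ref{lem:strip}, the slices cannot all be irreducible.
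\end{proof}

Maps of the sphere satisfying the condition of Lemma~\ref{lem:pocket} are thus encoded by trees whose root has a new type $*$. Such a root has $k\in\cD$ children, with tilts in $\{-1,0,1\}$ summing to $0$, and carries a face of degree $k$. Hence $U_*=[t^0]\sum_kq_kx^kP(t)^k$. For a tree $T$ of type $*$ we write $W(T)$ for the corresponding map and $y$ for the vertex of its root corner. Trees of type $1$ are identified with their slices.

\subsection{Labels and distances}
Give the root of a tree the label $0$. Give each other node $u$ the label $\ell(u)$ of its parent, minus the sum of the tilts of its earlier siblings.

Let $T$ have type $1$ or $*$. The two sides of each slice $u$ in $T$ extend to paths from its base to $o$, which we call \emph{rays}. We index the vertices of a ray by \emph{levels}, which decrease by one at each step. The left ray of $u$ starts at level $\ell(u)$. The right ray starts at $\ell(u)$ minus the tilt of $u$. Go around $T$ in contour order, and list the left ray of each node at its first visit and the right ray at its last visit. We regard this list as cyclic.

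\begin{lem}\label{lem:rays}
In $W(T)$, consecutive rays coincide at all levels at which both are defined. If two rays start at levels $l$ and $l'$, and $m$ is the least starting level along one of the two cyclic intervals between them (ends included), then their origins are at distance at most $l+l'-2m$. All rays reach $o$ at level $-\dist(y,o)$, and this is the least starting level of any ray.
\end{lem}
\begin{proof}
The first claim is read off from the rules. A node and its first child have the same left ray. The right ray of a node is the left ray of its next sibling. A node and its last child have the same right ray, except for one additional initial edge in case (B). The two rays of a leaf agree from the lower end of its base onwards. The last ray is glued to the first in $W(T)$.

It follows that the two rays in the second claim meet at level $m$. For the last claim, the apex of a strip is the lowest apex of its slices, and the apex of a leaf is the origin of one of its rays. Finally, the first ray is a geodesic from $y$ to $o$ that starts at level $0$.
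\end{proof}

\subsection{Slices via conditioned Galton--Watson trees}\label{sec:gw}
A \emph{hole} is a leaf at which a tree of type $1$ is to be grafted. A \emph{context} is a tree $C$ with exactly one hole. We write $C[S]$ for the result of grafting $S$, and $|C|$, $q(C)$, $\ell(C)$ for the size of $C$, its weight, and the label of its hole. A context is \emph{one-step} if no node strictly between the root and the hole has type $1$.

A \emph{blob} is what remains of a tree when the first nodes of type $1$ strictly below the root are turned into holes. Let $\Psi_j(x,u)$ count blobs of type $j$, with $u$ marking holes. Then $U_j=\Psi_j(x,U_1)$. Every blob of type $1$ contains a face, as one sees by repeatedly passing to the second child in rule (B). Let $J=\{0\le j\le d+1:U_j\ne0\}$.

\begin{lem}\label{lem:types}
We have $1\in J$. Any type in $J$ occurs below the root in some tree of any other type in $J$, and some context of type $1$ can be given a second hole. The set $J$ contains $0$ and $2$ if $\eps=1$, and only odd types if $\eps=2$. The sizes of the blobs of type $1$ with exactly one hole generate the group $g\Z$.
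\end{lem}
\begin{proof}
Rule (B) with $m=j+1$ passes from type $j$ to type $j+2$ without adding a face; call this a \emph{shift}. Let $k\in\cD$, and let $j\le2$ have the parity of $k-1$. Shifts lead from $j$ to $d$ or $d+1$ if $k>d$, and to $d-1$ if $k=d$. We can then finish with a single face of degree $k$, using (F) with trivial children, or (L).

A hole can be inserted at any face without changing the size. In case (F), use one of the children of tilt $1$, of which there are at least two. In case (L) we have $d\ge3$, and we use the rule $d-1\to(1,d-1)$, which can be repeated.

For even $k\in\cD$, this gives a tree of type $1$ and a one-hole blob of type $1$, both of size $k$. For odd $k,k'\in\cD$, the rule $1\to(0,2)$ gives the same with size $k+k'$. These sizes generate $g\Z$. All sizes of type $1$ lie in $g\Z$, because $W(S)$ is a map of the sphere.

Every type in $J$ leads to a face, and so to type $1$. Odd types in $J$ are reached from $1$ by shifts. If $J$ contains an even type, then it contains $0$ and $2$, since shifts apply and $U_0=U_2$. That type is then reached by $1\to(0,2)$ followed by shifts. Finally, if $\eps=2$ then slices are bipartite, so their tilts are odd.
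\end{proof}

\begin{prop}\label{prop:critical}
The series $U_j$, $j\in J$, have a common radius of convergence $\rho\in(0,\infty)$, at which they are finite and $\rho(U_0+2r)<z_q$. The series $\Psi_j$ and $\Psi_*$ converge in a neighbourhood of $(\rho,U_1(\rho))$, even if each node is given a weight slightly larger than $1$. Moreover $\partial_u\Psi_1(\rho,U_1(\rho))=1$.
\end{prop}
\begin{proof}
Lemma~\ref{lem:types} gives coefficientwise inequalities $U_i\ge c_1x^{a_1}U_j$ for $i,j\in J$, and $U_1\ge c_2x^{a_2}U_1^2$. So the radius is common and finite, and the series are finite there. The radius is positive because $z_q>0$ and the number of rooted maps grows only exponentially.

Write the system on $J$ as $U=\Phi(x,U)$. Its Jacobian $A(x)=\partial_U\Phi(x,U(x))$ is an irreducible nonnegative matrix that increases with $x$. For $x<\rho$, the identity $U'=AU'+\partial_x\Phi$ shows that its spectral radius is less than $1$. Each nonzero entry lies on a cycle of entries whose product is at most $1$. Hence $A(\rho)$ is finite, with spectral radius at most $1$.

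Suppose that $z_q<\infty$, so that $\cD$ is infinite. The odd element $j$ of $\{d,d+1\}$ then lies in $J$, and
\[
A_{j1}=\sum_k(k-1)q_kx^k[t^{j-1}]P(t)^{k-2}.
\]
By the local central limit theorem, $[t^{j-1}]P(t)^{k-2}$ is of order $k^{-1/2}(U_0+2r)^k$ for large $k\in\cD$. There is no parity obstruction, since $U_0=0$ only if all these $k$ are even. As $A_{j1}(\rho)<\infty$, hypothesis \eqref{eq:hyp} forces $\rho(U_0+2r)<z_q$. In all cases, then, $\Phi$ is analytic at $(\rho,U(\rho))$.

Delete the row and the column of type $1$ from $A(\rho)$. The remaining matrix $A'$ has spectral radius less than $1$, so $A'v<v$ for some positive vector $v$. For small $\eta>0$, the vector $U(\rho)+\eta v$ is a strict supersolution of the equations with $j\ne1$. It remains one when $x$, $u$ and the weight per node are slightly increased. This bounds the blob series, including $\Psi_1$ and $\Psi_*$.

Differentiating $U_1=\Psi_1(x,U_1)$ gives $\partial_u\Psi_1\le1$ at $(\rho,U_1(\rho))$. Strict inequality would contradict Pringsheim's theorem, by the implicit function theorem.
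\end{proof}

Define a random blob $B$ of type $1$, with size $w(B)$ and $\xi(B)$ holes, by giving it probability $q(B)\rho^{w(B)}U_1(\rho)^{\xi(B)-1}$. By Proposition~\ref{prop:critical}, $\bE\xi=1$ and the number of nodes of $B$ has an exponential moment. By Lemma~\ref{lem:types}, $\sigma^2=\mathrm{Var}\,\xi>0$ and $\bP(\xi=1)>0$. Put $\bar w=\bE w$ and $u_N=[x^N]U_1$.

As a series in $x^g$, the function $U_1$ is aperiodic by Lemma~\ref{lem:types}, and the smooth implicit-function schema \cite[Theorem VII.3]{FS} applies to $U_1=\Psi_1(x,U_1)$. With $s=\sqrt{1-x/\rho}$ and $\gamma_1=\sqrt{2\bar w}/\sigma$, it gives
\begin{equation}\label{eq:asymp}
U_1(x)=U_1(\rho)\big(1-\gamma_1s+O(s^2)\big),\qquad
\frac{u_N\rho^N}{U_1(\rho)}\sim\frac{g\gamma_1}{2\sqrt\pi}\,N^{-3/2}.
\end{equation}
Singularity analysis of $U_*=\Psi_*(x,U_1)$ gives
\begin{equation}\label{eq:zeta}
[x^N]U_*\sim\zeta u_N,\qquad \zeta=\partial_u\Psi_*(\rho,U_1(\rho))\in(0,\infty).
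\end{equation}
The constant $\gamma>0$ of Theorem~\ref{thm:weighted} is defined by
\begin{equation}\label{eq:gamma}
1+U_1(x)=\big(1+U_1(\rho)\big)\Big(1-\gamma\sqrt{1-x/\rho}+O(1-x/\rho)\Big)\qquad(x\uparrow\rho).
\end{equation}

Let $\bP_N$ be the law of an irreducible slice of tilt $1$ and size $N$, chosen with probability proportional to its weight. Its nodes of type $1$ form the \emph{reduced tree}. Under $\bP_N$ this is a Galton--Watson tree built from independent copies of $B$, conditioned on the sum of their sizes being $N$.

\section{Convergence to the Brownian snake}\label{sec:snake}

Let $k$ be the number of nodes of the reduced tree, and let $v_0,\ldots,v_{2k-2}$ be its contour sequence. For $t=i/(2k-2)$, let $C_N(t)$ be the generation of $v_i$ in the reduced tree and let $Z_N(t)=\ell(v_i)$. Extend both functions linearly to $[0,1]$. Recall that $n=N/2$, and let $c$ be as in Theorem~\ref{thm:weighted}.

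\begin{prop}\label{prop:snake}
Under $\bP_N$, for the topology of uniform convergence,
\[
\Big(\frac\sigma2\Big(\frac{\bar w}N\Big)^{1/2}C_N,\ cn^{-1/4}Z_N\Big)\convdist(\be,Z).
\]
\end{prop}

Let $Y_1,\ldots,Y_\xi$ be the labels of the holes of $B$. The proof has two ingredients.

\begin{lem}[Centring and variance]\label{lem:centre}
We have $\bE\sum_iY_i=0$ and $\beta^2:=\bE\sum_iY_i^2=\eps\sigma^2\gamma_1/(6\gamma)$.
\end{lem}

\begin{thm}[Addario-Berry, Donderwinkel, Goldschmidt and Mitchell {\cite[Theorem 1.1]{ADGM}}]\label{thm:adgm}
Consider a branching random walk in which each node independently has $\xi$ children, with displacements $Y_1,\ldots,Y_\xi$. Suppose that $\bE\xi=1$, $\mathrm{Var}\,\xi=\sigma^2>0$, $\bE\xi^3<\infty$, and that the support of $\xi$ has greatest common divisor $1$. Suppose also that $\bE\sum_iY_i=0$, $\beta^2=\bE\sum_iY_i^2<\infty$, and $\bP(\max_i|Y_i|>y)=o(y^{-4})$. Condition the tree to have $k$ nodes. Then its contour and label processes, divided by $k^{1/2}$ and $k^{1/4}$, converge jointly in distribution, for the uniform topology, to $(\frac2\sigma\be,\beta\sqrt{2/\sigma}\,Z)$.
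\end{thm}

\begin{proof}[Proof of Proposition~\ref{prop:snake}]
List the blobs in depth-first order, as an initial segment of an i.i.d.\ sequence $B_1,B_2,\ldots$. There are at most $N$ of them, and by \eqref{eq:asymp} the conditioning event has polynomially small probability. So standard exponential bounds survive the conditioning. With $\bP_N$-probability tending to one,
\begin{equation}\label{eq:lln}
\text{all blobs have $O(\log N)$ nodes, and}\quad\max_{i\le k}\Big|\sum_{l\le i}f(B_l)-i\,\bE f(B)\Big|\le N^{2/3},
\end{equation}
for any fixed function $f$ bounded by a multiple of the number of nodes. In particular $k\sim k_N:=\lfloor N/\bar w\rfloor$.

Let $\bP'_N$ be the law obtained by conditioning on $k=k_N$ instead. Theorem~\ref{thm:adgm} applies to $\bP_N'$ by Lemma~\ref{lem:centre}. Since $k_N\sim4n/(\sigma\gamma_1)^2$, we have
\[
\beta^2\,\frac2\sigma\,\sqrt{k_N}\sim\frac{4\beta^2}{\sigma^2\gamma_1}\sqrt n=\frac{2\eps}{3\gamma}\sqrt n=c^{-2}\sqrt n .
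\]
So the proposition holds under $\bP'_N$. We pass to $\bP_N$ by a familiar absolute continuity argument (compare \cite{Ko}).

Fix $\eta\in(0,1)$ and let $i=\lfloor(1-\eta)k_N\rfloor$. After $i$ blobs, let $X$ be the number of unfilled holes and $N'$ the size used so far. On the event that the tree is not yet complete, the laws of $(B_1,\ldots,B_i)$ under $\bP_N$ and $\bP'_N$ have the following densities with respect to the unconditioned law:
\[
\frac{\bP(X\text{ trees have total size }N-N')}{\bP(\text{one tree has size }N)},\qquad
\frac{\bP(X\text{ trees have }k_N-i\text{ blobs in all})}{\bP(\text{one tree has }k_N\text{ blobs})}.
\]
The second denominator is asymptotic to $(2\pi\sigma^2k_N^3)^{-1/2}$. By \eqref{eq:asymp}, the first is asymptotic to $g/\bar w$ times the same quantity. Thus the number of blobs and the size divided by $\bar w$ are attracted to the same $1/2$-stable law, with spans $1$ and $g/\bar w$. By Gnedenko's local limit theorem \cite[Theorem 4.2.1]{IL}, both densities equal
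\[
(1+o(1))\,X\eta^{-3/2}\exp\Big(-\frac{X^2}{2\sigma^2\eta k_N}\Big),
\]
uniformly for $X/\sqrt N$ in a compact subset of $(0,\infty)$ and $|N'-i\bar w|\le N^{2/3}$. These conditions hold with $\bP'_N$-probability arbitrarily close to one, since the rescaled {\L}ukasiewicz path converges to a Brownian excursion.

The two laws of $(B_1,\ldots,B_i)$ are therefore at total variation distance $o(1)$. This proves the convergence on each interval $[0,t]$ with $t<1$. The same argument with children explored from right to left gives tightness near $t=1$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:centre}}
For $x\le\rho$, let
\[
\cL(x,\theta)=\sum_Cq(C)x^{|C|}e^{-\theta\ell(C)},
\]
the sum being over one-step contexts of type $1$. Then $\cL(\rho,\theta)=\bE\sum_ie^{-\theta Y_i}$ and $\cL(x,0)=\partial_u\Psi_1(x,U_1(x))$. Put
\[
[i]=\frac{\sinh(i\theta/2)}{\sinh(\theta/2)},\qquad\lambda_i=U_ir^{1-i}[i],\qquad\Lambda(x,\theta)=\sum_{i\ge2}\lambda_i ,
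\]
with $[i]=i$ at $\theta=0$. By Proposition~\ref{prop:critical}, these series converge for $x\le\rho$ and small $\theta$.

\smallskip\noindent\emph{Step 1: if $\cL(x,\theta)=1$ then $\Lambda(x,\theta)=1$.}
Write $\omega=e^\theta$, and $f_\omega(t)=f(\omega t)$ for a series $f$. Let $\delta_{-1}=0$ and $\delta_1=1$. For the other $j\le d+1$, define $\delta_j$ like $\cL$, using one-step contexts of type $j$. Put $\delta P=\delta_0+\delta_1t$. Decomposing at the root gives
\begin{align}
\delta_j&=\sum_{m=1}^{j+1}\big(\delta_{j-m}U_{m+1}+\omega^{j-m}U_{j-m}\delta_{m+1}\big)&&(0\le j\le d-1),\label{eq:linB}\\
\delta_j&=[t^j]\ \delta P\sum_kq_kx^k\frac{P_\omega^{k-1}-P^{k-1}}{P_\omega-P}&&(j\ge d).\label{eq:linF}
\end{align}
The case $j=1$ is the assumption $\cL=1$. For $j>d+1$ we take \eqref{eq:linF} as a definition. We may assume $\omega\ne1$ when solving these equations. Indeed, \eqref{eq:linB} determines $\delta_2,\ldots,\delta_{d+1}$ continuously from $\delta_0$, $\delta_1$ and $\omega$, so formulas \eqref{eq:solB} and \eqref{eq:solF} below extend to $\omega=1$.

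Set
\[
Q=\sum_{j=-1}^{d+1}U_jt^j,\qquad K=t-\sum_{j=2}^{d+1}U_jt^j,\qquad\Delta=\sum_{j=2}^{d+1}\delta_jt^j .
\]
Then $Q+K=P$. Equation \eqref{eq:sysB} gives $QK=1+O(t^d)$, and \eqref{eq:linB} reads $(Q_\omega-K)\Delta=K\,\delta P+O(t^{d+1})$. We have the identity
\[
(Q_\omega-K)(K-K_\omega)=K(P_\omega-P)+QK-Q_\omega K_\omega=K(P_\omega-P)+O(t^d).
\]
Since $\Delta=O(t^2)$, and $K(P_\omega-P)$ has a nonzero constant term, it follows that
\[
\Delta=\delta P\,\frac{K-K_\omega}{P_\omega-P}+O(t^{d+2}).
\]

Now use the variable $\tau=r\omega^{1/2}t$. Write $\hat\delta_j=\delta_j(r\omega^{1/2})^{-j}$, so that $\delta_jt^j=\hat\delta_j\tau^j$. We have $P_\omega-P=r(\omega^{1/2}-\omega^{-1/2})(\tau-\tau^{-1})$, and hence
\[
\frac{K-K_\omega}{P_\omega-P}=r^{-2}\Big(\tau-\sum_{i=2}^{d+1}\lambda_i\tau^i\Big)(\tau+\tau^3+\cdots).
\]
Let $O$ and $E$ be the sums of $\lambda_i$ over odd $i\ge3$ and over even $i\ge2$. For $j\ge1$, let $G_j=\lambda_{j+1}+\lambda_{j+3}+\cdots$. Let $f_j=1-O$ for even $j$ and $f_j=-E$ for odd $j$. For $1\le j\le d+1$, the coefficient of $\tau^j$ in the last display is $r^{-2}(G_j+f_j)$. Therefore
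\begin{equation}\label{eq:solB}
r^2\hat\delta_j=\hat\delta_0(G_j+f_j)+\hat\delta_1(G_{j-1}+f_{j-1})\qquad(2\le j\le d+1).
\end{equation}
In \eqref{eq:linF} each quotient is a Laurent polynomial, so we may instead expand $1/(\tau-\tau^{-1})$ as $\tau^{-1}+\tau^{-3}+\cdots$. With \eqref{eq:sysF}, this gives
\begin{equation}\label{eq:solF}
r^2\hat\delta_j=\hat\delta_0G_j+\hat\delta_1G_{j-1}\qquad(j\ge d).
\end{equation}
Comparing the two formulas at $j=d$ and $j=d+1$, we find
\[
\hat\delta_0(1-O)=\hat\delta_1E,\qquad\hat\delta_1(1-O)=\hat\delta_0E .
\]
In particular \eqref{eq:solF} holds for all $j\ge2$. If $\eps=2$, then $\hat\delta_0=E=0$, so $O=1$. If $\eps=1$, then $\hat\delta_0$, $\hat\delta_1$ and $E$ are positive, so $\hat\delta_0=\hat\delta_1$ and $O+E=1$. In both cases $\Lambda=1$.

\smallskip\noindent\emph{Step 2: expansion of $\Lambda$.}
Step 1 applies at $(\rho,0)$, so $\Lambda(\rho,0)=1$. In this step $r$, $\lambda_i$ and $\delta_j$ are evaluated at that point. Since $\delta_j=\partial_u\Psi_j$ for $j\neq1$, we have $U_j(x)=U_j(\rho)-\gamma r^2s\,\delta_j+O(s^2)$. By \eqref{eq:solF}, for $j\ge2$,
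\[
\delta_jr^{1-j}=r^{-2}\sum_{i\ge j}\lambda_i ,
\]
except that $\delta_j=0$ when $\eps=2$ and $j$ is even. The derivative of $\Lambda(\cdot,0)=\sum_jjU_jr^{1-j}$ in the direction $\delta$ is therefore
\[
r^{-2}\sum_{i\ge2}\lambda_i\Big(\sum_{j=2}^i{}'\,j-\frac{i-1}2\Big)=\frac{\Sigma}{2\eps r^2},\qquad\text{where }\Sigma=\sum_{i\ge2}(i^2-1)\lambda_i>0 .
\]
Here the prime restricts the sum to odd $j$ when $\eps=2$. Also $[i]=i\big(1+(i^2-1)\theta^2/24+O(\theta^4)\big)$. As $\Lambda$ is an analytic function of $x,U_0,\ldots,U_{d-1}$ and $\theta^2$, we obtain
\begin{equation}\label{eq:Lambda}
\Lambda(x,\theta)=1-\frac{\gamma\Sigma}{2\eps}\,s+\frac\Sigma{24}\,\theta^2+O(s^2+\theta^4).
\end{equation}

\smallskip\noindent\emph{Step 3: conclusion.}
By Step 1 and \eqref{eq:Lambda}, the convex analytic function $\cL(\rho,\cdot)$ is not constant. So it exceeds $1$ on at least one side of $0$. Since $\cL(x,0)<1$ for $x<\rho$, there are solutions $\theta=\theta(x)$ of $\cL(x,\theta)=1$ that tend to $0$ as $x\uparrow\rho$. By Step 1 and \eqref{eq:Lambda}, they satisfy $\theta^2\sim12\gamma s/\eps$. On the other hand, \eqref{eq:asymp} gives
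\[
\cL(x,\theta)=1-\sigma^2\gamma_1s-\theta\,\bE\sum_iY_i+\frac{\beta^2\theta^2}2+O(s^2+s|\theta|+|\theta|^3).
\]
Substituting $\theta(x)$ shows first that $\bE\sum_iY_i=0$, and then that $6\gamma\beta^2/\eps=\sigma^2\gamma_1$. \qed

\subsection{Subsequential limits}
We next record what Proposition~\ref{prop:snake} says about the map $W(S)$. We always equip maps with the uniform probability measure on their vertices.

\begin{cor}\label{cor:subseq}
Under $\bP_N$, the ratio $|V(W(S))|/N$ converges in probability to a positive constant, and $cn^{-1/4}\dist(y,o)\convdist-\min Z$. Any sequence of values of $N$ has a subsequence along which $W(S)$, with distances multiplied by $cn^{-1/4}$, converges in distribution for the GHP distance to $[0,1]/\{D=0\}$ with the image of Lebesgue measure. Here $D$ is a random continuous pseudo-metric, defined jointly with $(\be,Z)$, such that $D\le D^*$.
\end{cor}
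\begin{proof}
Let $x_i$ be the left end of the base of $v_i$. By \eqref{eq:lln}, any ray belonging to the blob of $v_i$ starts within distance $O(\log N)$ of $x_i$, at a level within $O(\log N)$ of $\ell(v_i)$. Lemma~\ref{lem:rays} then gives $\dist(y,o)=-\min Z_N+O(\log N)$. It also gives, for $i\le j$,
\[
\dist(x_i,x_j)\le\ell(v_i)+\ell(v_j)-2\max\Big(\min_{i\le l\le j}\ell(v_l),\ \min_{l\le i\text{ or }l\ge j}\ell(v_l)\Big)+O(\log N).
\]
We now argue as in \cite[Section 3]{LG07}. By this bound and Proposition~\ref{prop:snake}, the functions $cn^{-1/4}\dist(x_i,x_j)$, interpolated on $[0,1]^2$, are tight. Any subsequential limit $D$, taken jointly with $(\be,Z)$, is a continuous pseudo-metric bounded by $D^\circ$. It vanishes on pairs $s\sim_\be t$, since these are limits of pairs of contour times that visit the same node. Hence $D\le D^*$. Every vertex lies on a face of some blob, so is within distance $O(\log N)$ of some $x_i$. This proves Gromov--Hausdorff convergence along the subsequence.

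For the measures, consider the vertices of a slice that are not on its right side. This set is additive over the slices of a strip, and rule (B) removes the vertex $b$ from it. So the counting measure on $V(W(S))\setminus\{o\}$ is a sum of three kinds of terms:
\begin{itemize}
\item a unit mass at $a$ for each trivial leaf of tilt $1$;
\item $d-1$ unit masses for each leaf of kind (L);
\item a mass $-1$ at $b$ for each node of kind (B).
\end{itemize}
Let $\nu(B)$ be the total mass contributed by a blob $B$. By \eqref{eq:lln}, $|V(W(S))|/k\to\bE\nu(B)$, and this limit is positive because there are at least $n/3$ vertices.

By Skorokhod's theorem, assume that the convergences above are almost sure, and embed all the spaces in one compact metric space. Let $f$ be a Lipschitz function on it. The total variation of the masses is $O(N)$. So moving the masses of each blob to the corresponding vertex $x_i$ changes the average of $f$ over vertices by $o(1)$. The $l$th blob is first visited at rescaled contour time $l/k+o(1)$, uniformly in $l$. By \eqref{eq:lln} applied to $\nu$, the average of $f$ converges to its integral against the image of Lebesgue measure.
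\end{proof}

\section{Short separating cycles}\label{sec:cycles}

A \emph{bipointed map} is an unrooted map of the sphere with two distinct marked vertices $y$ and $o$. A cycle is \emph{separating} if $y$ and $o$ lie strictly on different sides of it. Let $\cB$ be the class of bipointed maps in which every pocket contains $y$ or $o$. We use three finite measures on objects of size $N$.
\begin{itemize}
\item $\bA_N$ gives mass $q(T)/u_N$ to each tree $T$ of type $*$.
\item $\bB_N$ gives mass $q(M)/(u_N|\mathrm{Aut}(M,y,o)|)$ to each element of $\cB$.
\item $\bM_N$ gives the same mass to each irreducible bipointed map.
\end{itemize}
Note that $\bB_N$ is invariant under exchanging $y$ and $o$.

Throughout this section, $F$ is a bounded Lipschitz function for the GHP distance with two marked points. It is evaluated on a bipointed map of size $N$ after multiplying distances by $N^{-1/4}$. Functions of bipointed maps are evaluated on a tree $T$ through $W(T)$, and $\bE_N$ is expectation under $\bP_N$.

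\begin{prop}\label{prop:compare}
There is $\kappa\in(0,\infty)$ such that $\bM_N(F)=\kappa\,\bE_N[F]+o(1)$ for every $F$. Moreover, under $\bM_N/\bM_N(1)$ the ratio $|V(M)|/N$ converges in probability to a positive constant.
\end{prop}

The proof uses three lemmas, which are proved afterwards. Let $\alpha_K$ be the indicator that no short separating cycle meets the ball of radius $K$ about $y$, and define $\beta_K$ in the same way with $o$ in place of $y$.

\begin{lem}[Factorization at $y$]\label{lem:factor}
For $\varphi\in\{1,\alpha_K\}$ there is a constant $e(\varphi)$ such that, for $\psi\in\{1,\beta_K\}$ and every $F$,
\[
\bB_N(\varphi\psi F)=e(\varphi)\,\bE_N[\psi F]+o(1).
\]
Furthermore, $\bA_N(\dist(y,o)\le d)\to0$, and $|V|/N$ converges in $\bA_N$-measure to the constant of Corollary~\ref{cor:subseq}.
\end{lem}

\begin{lem}[Cycles far from both marks]\label{lem:middle}
The $\bB_N$-measure of the maps that have a short separating cycle at distance more than $K$ from both $y$ and $o$ is $O(K^{-1/2})$, uniformly in $N$.
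\end{lem}

\begin{lem}[Lower bound]\label{lem:lower}
We have $\liminf_N\bM_N(1)>0$.
\end{lem}

\begin{proof}[Proof of Proposition~\ref{prop:compare}]
We first compare $\bM_N$ with $\bB_N$. If a short cycle bounds no face, both of its sides are pockets. So a map in $\cB$ is irreducible if and only if it has no short separating cycle.

Conversely, let $M$ be irreducible. The boundary of a pocket is then either a tree, or a cycle of length $d$ bounding a face on its other side. So the complement of a pocket consists of its boundary and at most one face, which has degree $d$. This has two consequences. First, $(M,y,o)\in\cB$ whenever $\dist(y,o)>d$. Second, if $M$ is rooted at a corner of $y$, it satisfies the condition of Lemma~\ref{lem:pocket}, unless the root face has degree $d$ and is incident to $o$.

Choose the corner at $y$ uniformly. The exception concerns at most $d$ of the at least $n/3$ choices of $o$. So for every set $\mathcal E$ of bipointed maps,
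\[
\bM_N(\mathcal E)\le\bA_N(\mathcal E)+\frac{3d}n\,\bM_N(1).
\]
By \eqref{eq:zeta}, $\bM_N(1)$ is bounded. Lemmas~\ref{lem:factor} and~\ref{lem:lower} now give the claim about $|V(M)|$, and show that $\bM_N(\dist(y,o)\le d)\to0$. Thus $\bM_N$ is within $o(1)$, in total variation, of the restriction of $\bB_N$ to maps with no short separating cycle. By Lemma~\ref{lem:middle},
\begin{equation}\label{eq:MB}
\limsup_N\big|\bM_N(F)-\bB_N(\alpha_K\beta_KF)\big|=O(K^{-1/2}).
\end{equation}
Also $e(1)=\lim\bB_N(1)>0$, by Lemma~\ref{lem:lower}.

We now exchange the two marks. Let $\check F$ be $F$ with $y$ and $o$ swapped. Lemma~\ref{lem:factor} and the symmetry of $\bB_N$ give, up to errors $o(1)$,
\begin{gather*}
e(1)\,\bE_N[\beta_KF]=\bB_N(\beta_KF)=\bB_N(\alpha_K\check F)=e(\alpha_K)\,\bE_N[\check F],\\
e(1)\,\bE_N[\check F]=\bB_N(\check F)=\bB_N(F)=e(1)\,\bE_N[F].
\end{gather*}
One more application of Lemma~\ref{lem:factor} yields
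\[
\bB_N(\alpha_K\beta_KF)=e(\alpha_K)\,\bE_N[\beta_KF]+o(1)=\frac{e(\alpha_K)^2}{e(1)}\,\bE_N[F]+o(1).
\]
Take $F=1$ in \eqref{eq:MB} and let $K\to\infty$. This shows that $e(\alpha_K)^2/e(1)$ and $\bM_N(1)$ converge to a common limit $\kappa$, which is positive by Lemma~\ref{lem:lower}. Applying \eqref{eq:MB} to a general $F$ finishes the proof.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:factor}}
A pocket that contains $y$ contains every face incident to $y$. So by Lemma~\ref{lem:pocket}, an element of $\cB$ rooted at any corner of $y$ is encoded by a tree of type $*$. For every function $H$ we therefore have
\begin{equation}\label{eq:BA}
\bB_N(H)=\bA_N(\varphi_0H),\qquad\text{where }\varphi_0=\mathbf 1_\cB/\deg y .
\end{equation}

\smallskip\noindent\emph{Step 1: the top of the tree.}
Put $\pi(C)=q(C)\rho^{|C|}$. The sum of $\pi$ over one-step contexts is $1$ for type $1$ and $\zeta$ for type $*$. Stack independent one-step contexts of type $1$, each with law $\pi$. The labels of the successive holes form a random walk, which is centred and nondegenerate by Lemma~\ref{lem:centre}. It therefore goes below every level.

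Let $\cC_K$ be the set of contexts of type $*$ whose hole is the first node of type $1$ on its ancestral line to have label less than $-K-d$. It follows that $\pi(\cC_K)=\zeta$.

For a fixed context $C$, the trees $C[S]$ of size $N$ have $\bA_N$-mass $q(C)u_{N-|C|}/u_N$, which tends to $\pi(C)$ by \eqref{eq:asymp}. For finitely many $C\in\cC_K$ and large $N$, these sets of trees are disjoint. Indeed, two subtrees of size more than $N/2$ are nested, and each hole is the first of its kind on its ancestral line. Since $\bA_N(1)\to\zeta$, we conclude that, in total variation,
\begin{equation}\label{eq:mix}
\bA_N=\sum_{C\in\cC_K,\ |C|<N}\pi(C)\cdot\big(\text{law of $C[S]$ under }\bP_{N-|C|}\big)+o(1).
\end{equation}
In the same way, \eqref{eq:mix} holds with $\bA_N$ replaced by $\bP_N$ and $\cC_K$ by the set of one-step contexts of type $1$.

\smallskip\noindent\emph{Step 2: a context is a bounded modification.}
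Fix a context $C$ of type $1$ or $*$, and a level $l$ below the starting levels of all its rays. By Lemma~\ref{lem:rays}, these rays coincide at all levels up to $l$. In $W(C[S])$, the two sides of $S$ are therefore glued directly to each other below level $l$, just as in $W(S)$. Above that level the gluing is prescribed by $C$.

So if the sides of $S$ are long enough, $W(C[S])$ is obtained from $W(S)$ by opening a bounded initial part of the seam and filling the slit with a map that depends only on $C$. By Corollary~\ref{cor:subseq}, the length of the sides tends to infinity in probability.

This operation changes the number of vertices by $O(1)$. It also changes distances by $O(1)$, as one sees by rerouting a geodesic between its first and last visits to the modified region. With probability tending to one, it affects neither the ball of radius $K+d$ about $o$ nor which cycles of that ball are separating. Using Corollary~\ref{cor:subseq} to bound the diameter, we obtain
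\begin{equation}\label{eq:stable}
(\psi F)(C[S])-(\psi F)(S)\to0\quad\text{in probability under }\bP_{N-|C|}.
\end{equation}
Together with \eqref{eq:mix}, these remarks also prove the last sentence of the lemma.

\smallskip\noindent\emph{Step 3: the size does not matter.}
Let $a_N=\bE_N[\psi F]$. By \eqref{eq:stable} and the type $1$ version of \eqref{eq:mix},
\[
a_N=\sum_C\pi(C)\,a_{N-|C|}+o(1),
\]
where the sum is over one-step contexts of type $1$. Any pointwise subsequential limit of $(a_{N+gi})_{i\in\Z}$ is thus a bounded harmonic function for a random walk on $\Z$. The steps of this walk generate $\Z$, by Lemma~\ref{lem:types}. Such a function is constant by the Choquet--Deny theorem \cite{CD}. Hence $a_{N-gi}-a_N\to0$ for each fixed $i$.

\smallskip\noindent\emph{Step 4: the context determines the neighbourhood of $y$.}
Let $C\in\cC_K$. A vertex $v$ on the boundary of $S$ lies on a ray at a level at most $\ell(C)$. By Lemma~\ref{lem:rays},
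\[
\dist(v,o)\le\dist(y,o)+\ell(C),\qquad\text{so}\qquad\dist(y,v)\ge-\ell(C)>K+d .
\]
Thus the ball of radius $K+d$ about $y$ avoids $S$. When the sides of $S$ are long enough, this ball depends only on $C$. Moreover $S$ is connected and contains $o$, so the face containing $o$ in any submap of the ball also depends only on $C$.

It follows that $\deg y$ and $\alpha_K$ are functions of $C$. So is $\mathbf 1_\cB$. Indeed, a pocket containing neither $y$ nor $o$ must contain the root face, so it has $y$ on its boundary, and its boundary lies in the ball.

Combining \eqref{eq:BA}, \eqref{eq:mix}, \eqref{eq:stable} and Step 3 gives the result, with $e(\varphi)=\sum_{C\in\cC_K}\pi(C)\,(\varphi_0\varphi)(C)$. Since $e(\varphi)=\lim\bB_N(\varphi)$, the constant $e(1)$ does not depend on $K$. \qed

\subsection{Proof of Lemma~\ref{lem:middle}}
Mark a vertex on such a cycle, of length $k\le d$, and cut along the cycle. This gives two rooted maps with outer faces of degree $k$, pointed at $y$ and at $o$. Their sizes $N_1$ and $N_2$ are at least $K$ and sum to $N$.

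In each of the two maps, a pocket that does not contain the outer face is a pocket of the original map and misses the other mark. It therefore contains the marked vertex. By Lemma~\ref{lem:pocket}, such maps are counted by $[t^0]P(t)^k$, which is a polynomial in $U_0$ and $U_1$.

By \eqref{eq:asymp} and the coefficientwise inequalities in the proof of Proposition~\ref{prop:critical}, the coefficients of $U_0$ and $U_1$ are $O(N^{-3/2}\rho^{-N})$. This bound is preserved by products. So the measure in question is at most a constant times
\[
N^{3/2}\sum_{K\le N_1\le N-K}N_1^{-3/2}(N-N_1)^{-3/2}=O(K^{-1/2}).\tag*{\qed}
\]

\subsection{Proof of Lemma~\ref{lem:lower}}
A \emph{patch} is an irreducible map bounded by a cycle of length $m>d$, with the following property: any path that joins two distinct boundary vertices and uses no boundary edge is strictly longer than their distance along the boundary.

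We check that a patch exists. If $\cD$ has an element $m>d$, take a single face of degree $m$. Otherwise $\cD=\{d\}$ with $d\ge3$, and the following maps will do.
\begin{itemize}
\item For $d=3$, take a square antiprism, and join a new vertex to the four corners of one square face. The other square is the boundary.
\item For $d=4$, take a hexagonal prism, and join a new vertex to three alternate corners of one hexagonal face. The other hexagon is the boundary.
\item For odd $d\ge5$, join each vertex of a cycle of length $d+1$ to a central vertex by a path of length $(d-1)/2$.
\item Subdividing every edge once turns a patch for $d$ into a patch for $2d$. This covers the remaining values.
\end{itemize}

Fix a patch, with boundary length $m$ and size $N_0$. Let $S$ be an irreducible slice of tilt $1$ and size $N-2N_0$, with $|R|=p\ge m$. Write $a_0,\ldots,a_{p+1}$ and $b_0,\ldots,b_p$ for its sides. Glue the path $a_0,\ldots,a_{p-m+1}$ to the path $b_{m-1},\ldots,b_p$. The result is an annulus, whose upper and lower boundaries are cycles of length $m$.

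Its universal cover is the periodic strip in which each copy of $S$ is followed by $m-1$ trivial slices of tilt $1$. The height is $1$-Lipschitz on this strip and drops by $m$ over a period. So every cycle that goes around the annulus has length at least $m>d$. Every other short cycle lifts to the strip, and bounds a face by Lemma~\ref{lem:strip}. Glue a copy of the patch to each boundary, with a fixed boundary edge placed on $a_0b_0$ and on $a_pa_{p+1}$ respectively. By Lemma~\ref{lem:glue}, we obtain an irreducible map of the sphere, of size $N$.

This map and the two oriented edges determine $S$. They locate the patches, and hence the annulus. In its cover, the lower boundary lifts to a descending line $(x_i)_{i\in\Z}$, which every descending path can be continued to join. So the height is determined, up to a constant, as $\lim_{i\to\infty}(\dist(\cdot,x_i)-i)$. The path $R$ is then the leftmost descending path from $b_0$, stopped on that line, and cutting along it recovers $S$.

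Let $\mathcal Z_N$ be the total weight of rooted irreducible maps of size $N$. There are $N$ choices for a second oriented edge. The condition $p\ge m$ has probability tending to one, by Corollary~\ref{cor:subseq}. So $N\mathcal Z_N$ is at least a positive constant times $u_{N-2N_0}$, which is of the order of $u_N$. Finally,
\[
\bM_N(1)=\frac1{Nu_N}\sum_{M\text{ rooted}}q(M)\,|V(M)|\,(|V(M)|-1)\ge\frac{N\mathcal Z_N}{36\,u_N}.\tag*{\qed}
\]

\section{The proof of Theorem~\ref{thm:weighted}}\label{sec:proof}

By Lemma~\ref{lem:lower}, $M_n$ is well defined for all large $n$ with $2n\in g\Z$. Under $\bM_N/\bM_N(1)$, the map has the law of $M_n$ biased by $|V|(|V|-1)$, and $(y,o)$ is a uniform pair of distinct vertices. The ratio $|V|/N$ is bounded away from $0$ and $\infty$. By Proposition~\ref{prop:compare}, it converges in probability to a constant under the biased law. So the bias is negligible in total variation. Applying Proposition~\ref{prop:compare} again, we get
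\begin{equation}\label{eq:final}
\bE\,F(M_n,y_n,o_n)=\bE_N[F]+o(1)
\end{equation}
for every bounded Lipschitz $F$, where $y_n$ and $o_n$ are independent uniform vertices of $M_n$.

Pass to a subsequence as in Corollary~\ref{cor:subseq}. By \eqref{eq:final}, the rescaled map $M_n$ converges along it to $[0,1]/\{D=0\}$, where $D\le D^*$. As $y_n$ and $o_n$ are uniform, this GHP convergence implies
\[
cn^{-1/4}\dist(y_n,o_n)\convdist D(\mathsf u,\mathsf v),
\]
with $\mathsf u,\mathsf v$ uniform on $[0,1]$ and independent of each other and of everything else. On the other hand, \eqref{eq:final} and Corollary~\ref{cor:subseq} show that the same variables converge in distribution to $-\min Z$. By \eqref{eq:reroot}, we therefore have $D(\mathsf u,\mathsf v)\eqdist D^*(\mathsf u,\mathsf v)$.

Since $D\le D^*$, the two pseudo-metrics almost surely agree almost everywhere, and hence everywhere by continuity. So every subsequential limit is the Brownian map, which proves \eqref{eq:main}. \qed

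\appendix
\section{Notes about constants}\label{sec:constants}

The table gives the result of solving \eqref{eq:sysB} and \eqref{eq:sysF} in five cases, with $q$ the indicator function of $\cD$. Recall that $n$ counts edges.

\begin{center}
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{lclcc}
Family & $d$ & Equations & $\gamma$ & $c^4$\\ \hline
Simple triangulations & $2$ & $U_1=x^6(1+U_1)^4$ & $1$ & $9/4$\\
Simple quadrangulations & $2$ & $U_1=x^4(1+U_1)^3$ & $2/\sqrt3$ & $3/4$\\
Irreducible quadrangulations & $4$ & $U_1=x^4+U_1^2$ & $2/3$ & $1/4$\\
$4$-connected triangulations & $3$ & $U_1=U_0^2,\ \ U_0=x^3+U_0^3$ & $1/\sqrt2$ & $9/8$\\
Simple maps & $2$ & $x^2=z(1-2z),\ \ 1+U_1=\frac{(1-z)^2}{1-2z}$ & $\sqrt2/3$ & $1/2$
\end{tabular}
\end{center}

For the last row, define $\lambda\in(0,1)$ by $1-xU_0=xr(\lambda+\lambda^{-1})$. Summing the geometric series in \eqref{eq:sysF} gives $U_j=r^{j-1}\lambda^{j+1}/(1-\lambda^2)$ for $j\ge2$. The equations $U_0=U_2$ and $U_1=U_0U_2+U_3$ then give the stated parametrization with $z=\lambda^2$. The singularity is at $z=1/4$.

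A triangulation with $v$ vertices has $3v-6$ edges, and a quadrangulation has $2v-4$. So the first two rows recover the factors $(3/(4v))^{1/4}$ and $(3/(8v))^{1/4}$ of \cite{AA17}, and the third recovers the factor $(8v)^{-1/4}$ of \cite{Fl}. The last two rows give $(3/(8v))^{1/4}$ for $4$-connected triangulations with $v$ vertices, and $(2n)^{-1/4}$ for simple maps with $n$ edges.

\end{document}
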